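# Dynamical formation of scalar hair around a charged black hole in a cavity: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical simulations indicate that a superradiantly unstable Reissner-Nordström black hole (BH) in a cavity evolves into a BH with scalar hair. We study this process analytically, in the fully non-linear, spherically symmetric Einstein–Maxwell–Klein-Gordon system with mass and repulsive quartic terms. Data of any size containing a trapped sphere have a global evolution. If it stays uniformly away from extremality, we prove that it converges to a single static BH, with the scalar field oscillating at the final critical frequency. For generic data the limit has no growing mode, and it carries nodeless hair whenever the bald BH is unstable. We prove the non-extremality condition in two regimes. One allows any subextremal BH charge, near the onset of the instability. The other allows any value of the coupling $qQ$, for small $Q/M$. In both, hair formation is an unconditional theorem.

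## I. Introduction

The statement that black holes (BHs) have no hair can be read in two ways. In the terminology of Sanchis-Gual et al. [1], the *strong* no-hair hypothesis denies that hairy BHs exist, and the *weak* one denies that they form dynamically. A stationary solution suffices to refute the first. Refuting the second requires control of a non-linear evolution for all time.

Superradiance provides a natural mechanism. Hairy BHs bifurcate from Kerr at the threshold of the superradiant instability [2], and the growth of Proca hair has been simulated [3]. The same instability occurs in spherical symmetry for a charged scalar field around a Reissner-Nordström (RN) BH enclosed by a mirror [4].

This charged BH bomb was evolved numerically in [1,5]. The runs ended in a hairy BH with a nodeless scalar field at the critical frequency. Similar endpoints were found in anti-de Sitter (AdS) space [6] and with an axion potential [7]. The static solutions were constructed, and their stability tested numerically, in [8]. Their phase diagram was mapped in [9], where they were proposed as endpoints because of their larger entropy.

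The closest rigorous results concern AdS. Holzegel and Smulevici [10] proved that small spherical scalar perturbations of Schwarzschild-AdS decay. Zheng [11] constructed growing modes on RN-AdS and static hairy BHs bifurcating from it. We know of no proof, in either setting, that a superradiant instability ends in a hairy BH.

The purpose of this paper is to give such a proof for the model of [1]. Theorems 1 and 2 establish relaxation and identify the generic endpoint, for all parameters and data of any size, under a non-extremality condition. Theorem 3 proves that condition in two regimes. We do not prove it for the particular runs of [1].

We use Christodoulou's reduction to a transport equation [12], the redshift effect as exploited by Dafermos and Rodnianski [13], and the convergence method of Łojasiewicz and Simon [14]. The link between stability and the second variation of the area follows Hollands and Wald [15]. The main new ingredient is Lemma 3, by which the flux through the horizon controls the time dependence of the whole cavity.

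The paper is organized as follows. Section II presents the equations and Section III the estimates. Section IV states and proves the results, and Section V concludes. Two Appendices contain technical steps. We use $c=G=\hbar=4\pi\epsilon_0=1$, and write $C$ and $c$ for positive constants.

## II. Basic equations

We take the model of [1], with scalar charge $q$, mass $\mu$ and quartic coupling $\lambda\ge0$. In terms of $\psi=\sqrt{4\pi}\,\Phi$,

$$16\pi\mathcal L=\mathcal R-F_{\alpha\beta}F^{\alpha\beta}-2\overline{D_\alpha\psi}D^\alpha\psi-2U,\qquad U=\mu^2|\psi|^2+\frac{\lambda}{8\pi}|\psi|^4 .$$

Here $\mathcal R$ is the Ricci scalar and $D_\alpha=\nabla_\alpha+iqA_\alpha$. We write $U'=dU/d|\psi|^2$.

### A. Spacetime and electromagnetic split

We foliate spacetime by ingoing light cones,

$$ds^2=-\sigma^2N\,dv^2+2\sigma\,dv\,dr+r^2d\Omega^2,\qquad A_\alpha dx^\alpha=A\,dv .$$

Let $\mathcal Q(v,r)$ be the enclosed charge, and set

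$$g=\sigma N,\qquad D=\partial_v+iqA,\qquad W=1-\mathcal Q^2/r^2-r^2U .$$

With subscripts $r,v$ denoting derivatives, the Einstein–Maxwell equations give

$$\sigma_r=r\sigma|\psi_r|^2,\quad (rg)_r=\sigma W,\quad \mathcal Q_r=-qr^2\,\mathrm{Im}(\bar\psi\psi_r),\quad A_r=\frac{\sigma\mathcal Q}{r^2}, \tag{1}$$

$$N_v=-\frac{2r}{\sigma}\mathrm{Re}\big[\overline{D\psi}\,(D\psi+g\psi_r)\big],\qquad \mathcal Q_v=qr^2\,\mathrm{Im}\big[\bar\psi(D\psi+g\psi_r)\big]. \tag{2}$$

In particular,

$$(rN)_r=W-r^2N|\psi_r|^2. \tag{3}$$

### B. Charged Klein-Gordon equation

The scalar field obeys

$$D(r^2\psi_r)+\big[r^2(D\psi+g\psi_r)\big]_r=\sigma r^2U'\psi. \tag{4}$$

For $h=(r\psi)_r$ this becomes

$$Dh+\tfrac12(gh)_r=V\psi,\qquad V=\tfrac12\big[g_r+\sigma(rU'-iq\mathcal Q/r)\big], \tag{5}$$

or, equivalently,

$$\Big(D+\frac g2\partial_r+\frac{\sigma W}{2r}\Big)\frac hr=\frac{V\psi}{r}. \tag{6}$$

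The characteristics are the outgoing light rays, $dr/dv=g/2$. The term $\sigma W/2r$ is the redshift.

### C. Initial data

As in [8,9], the mirror is a Dirichlet wall at fixed areal radius $R$. There we impose

$$\psi=0,\quad \mathcal Q=Q,\quad N=N_R\equiv1-\frac{2M}R+\frac{Q^2}{R^2}>0,\quad \sigma=1,\quad A=-\frac QR. \tag{7}$$

The total mass $M$ and charge $Q$ are constant by (2). The last two conditions define the *mirror gauge*.

Integrating inwards, $r\psi=-\int_r^Rh\,dr$ and (1) express every field in terms of $h$. Thus (5) is a closed equation. Equations (2) hold at the mirror and propagate inwards by the Bianchi identity and current conservation. The angular Einstein equation also follows from the Bianchi identity.

Fix $M$, $Q$ and $0<r_0<R$. The data space $\mathcal D$ consists of all $h(0,\cdot)\in C^\infty[r_0,R]$ for which the inner sphere is trapped, $N(0,r_0)<0$. It carries the $C^\infty$ topology.

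The apparent horizon radius $a(v)$ is the largest zero of $N(v,\cdot)$. We call $a(v)\le r\le R$ the *exterior*. By (1), in mirror gauge,

$$\mathcal I[a,\psi]\equiv\int_a^R\sigma W\,dr=RN_R. \tag{8}$$

Since $\sigma W\le1$, this gives $a\le R(1-N_R)<R$.

We call a solution *non-extremal* if there are constants $v_0$, $w>0$ and $\Lambda$ such that

$$W\ge w,\quad|\psi|\le\Lambda\qquad\text{in the exterior, for } v\ge v_0. \tag{NE}$$

For an RN BH this says $|Q|<M$. If $\mu\neq0$ or $\lambda>0$, the second inequality follows from the first.

### D. Static solutions

Reparametrizing $v\to t$ and changing the phase of $\psi$, we can set $\sigma=1$ and $A=0$ at $r=a$. The equations keep their form in this *horizon gauge*. A *static BH* is a smooth exterior solution with $W>0$ that is independent of $t$ in this gauge.

For a time-independent solution of (1) and (4), the current $r^2\,\mathrm{Im}[\bar\psi(iqA\psi+g\psi_r)]$ is constant in $r$. It vanishes at the horizon, so (2) holds automatically. Up to a constant phase, $\psi=e^{i\vartheta}f$, where $\vartheta_r=-qA/g$, $f$ is real, and

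$$(r^2gf_r)_r+r^2\Big(\frac{q^2A^2}g-\sigma U'\Big)f=0,\qquad\mathcal Q_r=\frac{q^2r^2Af^2}g. \tag{9}$$

The BH is *hairy* if $f\not\equiv0$, and *nodeless* if $f$ vanishes only at the mirror.

Consider RN with $0<|Q|<M$, horizons $r_\pm$, $R>r_+$ and $A=Q(1/r_+-1/r)$. Expanding $\mathcal I$ and integrating by parts gives $\mathcal I[r_+,\psi]=RN_R-\mathcal E[\psi]+O(\psi^4)$. For $\psi=e^{i\vartheta}f$ with complex $f$,

$$\mathcal E=\int_{r_+}^Rr^2\Big[N|f_r|^2+\Big(\mu^2-\frac{q^2A^2}N\Big)|f|^2\Big]dr. \tag{10}$$

This form takes negative values exactly when $|q|>q_c$, where

$$q_c^2=\inf_{f(R)=0}\frac{\int r^2(Nf_r^2+\mu^2f^2)\,dr}{\int r^2A^2f^2N^{-1}dr}. \tag{11}$$

This is the onset of the superradiant instability.

## III. Estimates

### A. Global existence and area growth

**Lemma 1.** *All data in $\mathcal D$ have a unique smooth evolution on $[0,\infty)\times[r_0,R]$, and $a(v)$ is non-decreasing.*

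*Proof.* Both ends of $[r_0,R]$ are outflow boundaries. The coefficients $g,g_r,A,V\psi$ in (5) are at least one derivative smoother than $h$. Picard iteration along characteristics therefore gives a unique local solution, which depends smoothly on the data. It continues as long as $h$ is bounded and $N(v,r_0)<0$.

By (2), $N_v\le C|N|$ on compact sets. Hence each of the conditions $N<0$ and $N\le0$ persists at fixed $r$. So the inner sphere stays trapped and $a$ cannot decrease.

Put $S=-\ln\sigma=\int_r^Rr|\psi_r|^2dr$. The Cauchy–Schwarz inequality gives $|\psi|^2+|\mathcal Q-Q|\le CS$. Thus $\sigma=e^{-S}$ times any polynomial in $|\psi|$ and $\mathcal Q$ is bounded. It follows that $g$, $g_r$ and $V$ are bounded by constants independent of the solution. By (5), $\sup|h|$ grows at most exponentially. ∎

### B. Redshift

In the rest of this section we assume (NE) and take $v_0=0$. The zero $a(v)$ is then simple, so it is smooth in $v$. An outgoing ray traced to the past from the exterior stays there, and its radius does not increase. This is because $g\ge0$ in the exterior, and no ray can cross the line $r=a(v_1)$ outwards after time $v_1$.

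**Lemma 2.** *In the exterior, $\sigma\ge c$, $N\ge c(r-a)$, and each $\partial_r^jh$ is bounded uniformly in time. The bound depends on the solution only through $w$, $\Lambda$ and the initial $C^j$ norm.*

*Proof.* We have $0\le N\le1$ and $g_r=\sigma(W-N)/r$, so $|V\psi|\le C\sigma$. By (6), $|h|/r$ decreases along a ray whenever it exceeds a fixed constant. Hence $h$ is bounded. Equations (1) then give the lower bounds on $\sigma$ and $N$.

Differentiating (5) $j$ times shows that $y_j=r^{-j-1}\partial_r^jh$ satisfies

$$\Big(D+\frac g2\partial_r+(j+1)\frac{\sigma W}{2r}\Big)y_j=\text{terms with at most } j-1\text{ derivatives of }h. \tag{12}$$

Induction on $j$ completes the proof. ∎

The times $t$ and $v$ are therefore comparable.

### C. The horizon flux controls the cavity

We now use the horizon gauge, in which $\sigma W/2r\ge2\gamma$ with $\gamma=w/4R$. Let

$$p=(a,\mathcal Q,\psi)\big|_{r=a}\in\mathbb R^4,\qquad\zeta=D\psi\big|_{r=a}.$$

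Integrating (5) and using $D\psi(R)=0$,

$$a\zeta=\tfrac12(gh)(R)-\int_a^R(V+iq\sigma\mathcal Q/r)\psi\,dr, \tag{13}$$

so $\zeta$ is bounded. Equations (1)–(3) give

$$\dot a=\frac{2a^2|\zeta|^2}{W(a)},\qquad|\dot p|\le C|\zeta|. \tag{14}$$

With $b=\lim a$, it follows that $\int_t^\infty|\zeta|^2\le C(b-a)$. Hence

$$\rho(t)=e^{-\gamma t}+\int_0^te^{-\gamma(t-s)}|\zeta(s)|\,ds$$

tends to zero.

**Lemma 3.** *Throughout the exterior, $|\partial_th|\le C\rho(t)$.*

*Proof.* Let $k=\partial_th$. In horizon gauge, the fields at radius $r$ are obtained by integrating (1) *outwards*. They depend only on $p$ and on $h$ in $[a,r]$. Differentiating these integrals and using Lemma 2 and (14),

$$|\partial_t(\psi,\sigma,\mathcal Q,g,g_r,A)|(t,r)\le C\Big(|\zeta|+\int_a^r|k|\,dr'\Big).$$

Differentiate (6) in $t$ and integrate along the past ray from $(t,r)$. That ray stays at radii at most $r$, so

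$$|k(t,r)|\le Ce^{-2\gamma t}+C\int_0^te^{-2\gamma(t-s)}\Big(|\zeta(s)|+\int_{a(s)}^r|k(s,r')|\,dr'\Big)ds .$$

Let $y(r)$ be the supremum of $|k(t,r')|/\rho(t)$ over $t\le T$ and $a(t)\le r'\le r$, with $y=0$ if this set is empty. Since $\rho(s)\le e^{\gamma(t-s)}\rho(t)$ for $s\le t$,

$$y(r)\le C+\frac C\gamma\int_{r_0}^ry\,dr'.$$

Gronwall's inequality in the *radial* variable bounds $y$ independently of $T$. ∎

No smallness of the solution enters this argument.

### D. First law and gradient inequality

Regard $h$ as a function of $x=(r-a)/(R-a)\in[0,1]$, and call $(p,h)\in\mathbb R^4\times C^0[0,1]$ a *state*. Outward integration determines all its fields. Let $B(p,h)\in\mathbb R^4$ be the mismatch of $(N,\mathcal Q,\psi)$ with (7) at the mirror. The *residual* of a smooth state is

$$k=V\psi-iqAh-\tfrac12(gh)_r .$$

Along a solution, $B=0$ and $k=\partial_th$.

**Lemma 4.** *Let $\Sigma$ be a static BH with horizon radius $b$. There is $\theta\in[\frac12,1)$ such that all smooth states near $\Sigma$ with $B=0$ satisfy*

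$$|a-b|^\theta\le C\|k\|_\infty. \tag{15}$$

*Proof.* With $E=\exp(2iq\int_a^rA/g\,dr')$, the definition of $k$ integrates to

$$h=\mathcal F(p,h)-\frac2{gE}\int_a^rEk\,dr',\qquad\mathcal F=\frac2{gE}\int_a^rEV\psi\,dr'.$$

The ratios $rg/(r-a)$ and $A/(r-a)$ are averages of $\sigma W>0$ and $\sigma\mathcal Q/r^2$. So $\mathcal F$ is real analytic near $\Sigma$. It gains one derivative, so its fixed points are smooth.

Its derivative obeys $|\partial_h\mathcal F\,\delta h|(r)\le C\int_a^r|\delta h|$. This is a Volterra bound, so $1-\partial_h\mathcal F$ is invertible. The analytic implicit function theorem gives a family $h_p$ with zero residual, and

$$\|h-h_p\|_\infty\le C\|k\|_\infty. \tag{16}$$

At a state with zero residual, (1), (3) and (4) give, for an arbitrary variation,

$$\partial_r\Big\{\sigma\,\delta(rN)+2A\,\delta\mathcal Q+2r^2\,\mathrm{Re}\big[\overline{(iqA\psi+g\psi_r)}\,\delta\psi\big]\Big\}=0. \tag{17}$$

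At the horizon the expression in braces equals $-W\delta a$. At the mirror it is linear in $\delta B$. This is the first law of BH mechanics:

$$da=\nu(p)\cdot dB\quad\text{at }(p,h_p), \tag{18}$$

with $\nu$ analytic.

Set $\beta(p)=B(p,h_p)$ and $G(p)=a-\nu\cdot\beta$. By (18), $dG=-\beta\cdot d\nu$. Suppose $B(p,h)=0$. Then (16) gives $\beta=O(\|k\|)$. Applying (18) to the variation $h-h_p$, which has $\delta a=0$, gives $\nu\cdot\beta=O(\|k\|^2)$. Therefore

$$G=a+O(\|k\|^2),\qquad|\nabla G|\le C\|k\| .$$

The function $G$ is analytic on an open subset of $\mathbb R^4$ and equals $b$ at $\Sigma$. Łojasiewicz's inequality [14] states that $|G-b|^\theta\le C|\nabla G|$ near that point, for some $\theta\in[\frac12,1)$. This proves (15). ∎

## IV. Results

### A. General picture

**Theorem 1 (relaxation).** *Every non-extremal solution converges to a single static BH with the same $M$ and $Q$. The convergence holds in horizon gauge, in every $C^j$ norm on the exterior, at least as fast as an inverse power of $v$. In mirror gauge,*

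$$\psi(v,r)-e^{i\alpha(v)}\psi_\infty(r)\to0,\qquad\frac{d\alpha}{dv}\to q\phi_H,$$

*where $\phi_H=-\lim A(v,a(v))$ is the final horizon potential.*

**Theorem 2 (generic endpoint).** *Outside a meagre subset of $\mathcal D$, every non-extremal solution converges to a static BH with no growing spherical mode. This BH is either nodeless and hairy, or RN with $\mathcal E\ge0$. In particular, it is hairy if $|q|>q_c$. On an open set of data satisfying (NE) with common constants, the exceptional set is nowhere dense.*

To state when (NE) holds, define $X(v)^2=\int_a^R|h|^2r^{-1}dr$.

**Theorem 3 (non-extremality).** *In each of the following cases there is $\delta_0>0$ such that (NE) holds with $v_0=0$ and common constants.*

*(a) The parameters $0<|Q|<M$, $R>r_+$, $r_0\in(r_-,r_+)$, $\mu$ and $\lambda$ are fixed, and*

$$\big||q|-q_c\big|+\|\psi(0,\cdot)\|_{H^1}\le\delta_0 .$$

*(b) In units where $a(0)=1$, with $\varepsilon=2M-Q^2/R-1>0$ and $\ell=\varepsilon\ln(e+1/\varepsilon)$,*

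$$X(0)^2+Q^2+(1+|q|+\lambda^{2/3})\,\ell\le\delta_0 .$$

*In case (b), $\delta_0$ depends only on $R$ and $\mu$, locally uniformly.*

For RN, $\varepsilon=Q^2(1-1/R)$ in these units. By (11), $q_c|Q|$ stays bounded as $Q/M\to0$. So case (b) reaches arbitrarily far above the threshold. The three theorems combine as follows.

**Corollary (hair formation).** *Take a subextremal RN BH in a cavity with $|q|>q_c$. Suppose that $|q|-q_c$ is small enough, or that $|Q|/M$ is small enough for the given values of $R/M$, $\mu M$, $qQ$ and $\lambda Q^2/M^2$. Then every sufficiently small spherical perturbation relaxes to a static BH. For an open dense set of these perturbations, the limit is a nodeless hairy BH oscillating at its critical frequency.*

### B. Detailed description

#### 1. Relaxation: proof of Theorem 1

By Lemma 2 the orbit is precompact. By Lemma 3 each limit point is a static BH, with horizon radius $b$. Cover the limit set by finitely many neighbourhoods from Lemma 4, and take the largest $\theta$. At late times,

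$$b-a\le C\rho^{1/\theta}.$$

Define $Z=\int_t^\infty|\zeta|^2ds+\gamma\rho^2$. Then $Z\le C(b-a)+\gamma\rho^2\le C\rho^{1/\theta}$. Since $\dot\rho=|\zeta|-\gamma\rho$,

$$\dot Z=-(|\zeta|-\gamma\rho)^2-\gamma^2\rho^2\le-\gamma^2\rho^2 .$$

Hence $-\frac d{dt}Z^{1-\theta}\ge c\rho$. Using $|\zeta|=\dot\rho+\gamma\rho$ and $\gamma\rho^2\le Z$, we obtain

$$\int_t^{t'}(\rho+|\zeta|)\,ds\le CZ(t)^{1-\theta}. \tag{19}$$

By (14) and Lemma 3, the state moves with speed at most $C(\rho+|\zeta|)$. Its path therefore has finite length, and it converges.

The inequality $\dot Z\le-cZ^{2\theta}$ gives the rate. Interpolation with Lemma 2 gives convergence in $C^j$. Finally, the two gauges differ by the phase $\alpha=-q\int A(v,a(v))\,dv$, which gives the frequency. ∎

#### 2. Generic endpoint: proof of Theorem 2

Let $\Sigma$ be a static BH. Apply (17) to variations that preserve (7). It shows that $\Sigma$ is a critical point of $\mathcal I[b,\cdot]$ on $\{\psi\in H^1:\psi(R)=0\}$. Let $\mathcal I''$ denote the Hessian there. Appendix A proves the following.

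**Lemma 5.** *(i) If $\Sigma$ has no growing mode, then $\mathcal I''\le0$.*

*(ii) If $\Sigma$ has a growing mode, there is $\epsilon_*>0$ with the following property. The solutions from a non-empty open set of data cannot all remain, after a common time, within $\epsilon_*$ of $\Sigma$ in $C^2$.*

*Reduction to constant final area.* Let $\mathcal D_n$ be the set of data satisfying (NE) with $v_0=\Lambda=1/w=n$. It is closed, because a point strictly outside the horizon stays so for nearby data. Its boundary is thus nowhere dense. It suffices to show that each non-empty open $\mathcal O\subset\mathcal D_n$ contains a non-empty open set on which the conclusion holds.

Shrink $\mathcal O$ so that the $C^3$ bounds of Lemma 2 are uniform. The limits then lie in a compact set of static BHs. By (15) with $k=0$, the horizon radius is locally constant on that set, so it takes finitely many values.

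The function $b=\sup_va(v)$ is lower semicontinuous on $\mathcal O$. Hence the set $\mathcal O'$ where it takes its largest value is open.

*Absence of growing modes.* Take data in $\mathcal O'$, with limit $\Sigma$. At a late time, all nearby solutions are close to $\Sigma$. They have the same $b$, so they also have small $Z$. Estimate (19) holds while they remain near $\Sigma$, and it prevents them from leaving.

By interpolation they stay close in $C^2$. Lemma 5 then shows that $\Sigma$ has no growing mode and that $\mathcal I''\le0$. If $\Sigma$ is RN, this says $\mathcal E\ge0$.

*Absence of nodes.* Let $\Sigma$ be hairy. Uniqueness for (9) gives $f(b)\ne0$. Suppose $\psi(r_1)=0$ with $b<r_1<R$. Then $\psi_r(r_1)\ne0$.

Let $\psi^s$ equal $\psi$ for $r<r_1$ and $e^{is}\psi$ for $r>r_1$. This leaves $\sigma$, $\mathcal Q$ and $W$ unchanged. So $u=\partial_s\psi^s|_{s=0}$ satisfies $\mathcal I''(u,u)=0$.

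Now apply (17) on each side of $r_1$. The derivative of $\mathcal I$ at $\psi^s$ in a direction $\chi$ is a fixed non-zero multiple of

$$\mathrm{Re}\big[(e^{is}-1)\psi_r(r_1)\bar\chi(r_1)\big].$$

Thus $\mathcal I''(u,\cdot)\ne0$. A null vector of a semidefinite form lies in its kernel, so $\mathcal I''$ is indefinite. This is a contradiction. ∎

With Lemma 5(i), this also proves that every static BH with a node has a growing mode, as does RN for $|q|>q_c$.

#### 3. Non-extremality: proof of Theorem 3

We use the mirror gauge. Note that $\|\psi\|_{H^1(a,R)}\le CX$. Hence $\sigma\ge c$ and $N\ge c(r-a)$ as long as $X\le1$ and $W\ge w$. Equation (5) gives

$$\partial_v\frac{|h|^2}r+\partial_r\frac{g|h|^2}{2r}+\frac{\sigma W}{2r^2}|h|^2=\frac2r\mathrm{Re}(V\psi\bar h).$$

On integrating over the exterior, both boundary terms have a favourable sign. So $\frac{d}{dv}X^2\le-cX^2+CX\|V\psi\|_{L^2}$, and

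$$X(v)\le X(0)+C\sup_{v'\le v}\|V\psi\|_{L^2}. \tag{20}$$

In case (b), assume for a continuity argument that $X\le1$ and $W\ge\frac12$. Integrating (3) gives

$$\int_a^R\big(r^2N|\psi_r|^2+\mathcal Q^2/r^2+r^2U\big)dr=R(1-N_R)-a\le\varepsilon .$$

Split $\int|\psi_r|dr$ at $r=a+\varepsilon$. Use $X\le1$ on the inner part, and the last inequality with $N\ge c(r-a)$ on the outer part. This gives $|\psi|^2\le C\ell$. Consequently,

$$\|V\psi\|_{L^2}\le C\sqrt\ell\,(1+|q|\sqrt\varepsilon+\lambda\ell)\le C\sqrt{\delta_0},$$

$$\mathcal Q^2\le Q^2+2\|\mathcal Q\|_{L^2}\|\mathcal Q_r\|_{L^2}\le Q^2+C|q|\ell\le C\delta_0,\qquad r^2U\le C\delta_0 .$$

For small $\delta_0$ we obtain $X\le\frac12$ and $W\ge\frac34$, which improves the assumptions.

It remains to check that $W\ge\frac12$ at $v=0$. It holds near the mirror. If it holds on $[r_1,R]$ with $r_1\ge a$, then $N\ge c(r-r_1)$ there, and the same estimates give $W\ge\frac34$ on $[r_1,R]$. So it extends to the horizon. This proves (b). Case (a) is proved in Appendix B. ∎

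#### 4. Impact of the scalar field charge and mass

Several trends reported in [1] now follow from (9).

*The BH discharges.* Since $(A\mathcal Q)_r\ge0$, the functions $A$ and $\mathcal Q$ have the same sign, and $|\mathcal Q|$ is non-decreasing. Let $Q_H=\mathcal Q(b)$. If $qQ_H=0$, Gronwall's inequality gives $qA\equiv0$. Multiplying (9) by $f$ and integrating then gives $f\equiv0$. So every hairy endpoint has $0<Q_H/Q<1$.

*Large $qQ$ gives almost complete discharge.* For a nodeless BH and $\chi=R-r$, integration by parts gives

$$\int_b^Rr^2\Big[g\chi_r^2+\Big(\sigma U'-\frac{q^2A^2}g\Big)\chi^2\Big]dr=\int_b^Rr^2gf^2\big[(\chi/f)_r\big]^2dr\ge0 .$$

In case (b), $\sigma$ and $g/(r-b)$ are bounded above and below, and $|A|\ge c|Q_H|(r-b)$. For $\lambda=0$ this yields

$$\frac{Q_H}Q\le\frac{C(R,\mu)}{|qQ|}.$$

The Corollary therefore includes evolutions that transfer all but an arbitrarily small fraction of the charge to the hair.

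*The mass changes the profile.* Take $f>0$. If $\mu=\lambda=0$, then $(r^2gf_r)_r<0$, so $f$ decreases monotonically. Otherwise $f_r(b)=bU'f/W>0$, so $f$ has an interior maximum.

## V. Conclusions

We have proved that the charged BH bomb ends, generically, in a nodeless hairy BH oscillating at the critical frequency. The result is unconditional in the two regimes of Theorem 3. It rigorously refutes the weak no-hair hypothesis in a cavity, within spherical symmetry.

For all other parameters, the only alternative to relaxation is a failure of (NE) at arbitrarily late times. Under (NE), the overshoots and "explosions" seen in [1] must die out, and periodic or chaotic final states cannot occur.

The tabulated runs of [1] have $Q=0.9M$, $\mu M=0.1$, areal mirror radius at least $10M$, and $qM\ge0.8$. In units $M=1$, the trial function $f=\max(10-r,0)$ in (11) gives $q_c^2<275/850$, so $q_c<0.57$. Theorem 2 thus applies to these parameters with a hairy endpoint, provided (NE) holds. We have not proved (NE) for them. Any proof must deal with the fact that charged scalar fields can drive a BH to extremality [16].

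Uniqueness of the nodeless endpoint for given $M$ and $Q$, and its stability outside spherical symmetry, also remain open.

## Appendix A: Mode analysis

Here we prove Lemma 5.

*Reduction.* At $\Sigma$ we have $\partial_\psi\mathcal I=0$ and $\partial_a\mathcal I=-\sigma W\ne0$. So (8) determines $a$ as an analytic function of $h\in C^0[0,1]$ near $\Sigma$. Its first derivative vanishes at $\Sigma$, and its Hessian $\mathcal H$ is a positive multiple of $\mathcal I''$.

By (13) and (14), equation (5) in horizon gauge is autonomous:

$$h_t+\xi h_x+\kappa h=V\psi,\qquad\xi=\frac{g/2-(1-x)\dot a}{R-a},\quad\kappa=\frac{g_r}2+iqA .$$

The maps from $h$ to $\xi$, $\kappa$ and $V\psi$ are analytic from $C^j$ to $C^{j+1}$. By the mean value theorem, the difference $u$ of two solutions obeys a real-linear equation

$$u_t+\xi u_x+\kappa u=\mathcal K(t)u .$$

Let $\mathcal P$ be its propagator, and $\mathcal T$ the propagator of its left side. A subscript $\Sigma$ denotes the linearization at $\Sigma$.

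By (12), $\|\mathcal T(t+\tau,t)\|_{C^1}\le Ce^{-2\gamma\tau}$, and $\mathcal T_\Sigma$ decays likewise in every $C^j$. The operator $\mathcal K_\Sigma$ maps $C^j$ to $C^{j+1}$. If both solutions are within $\epsilon_*$ of $\Sigma$ in $C^2$, then $\|\mathcal K-\mathcal K_\Sigma\|_{C^0\to C^1}\le C\epsilon_*$.

Duhamel's formula reads

$$\mathcal P(t,0)=\mathcal T(t,0)+\int_0^t\mathcal T(t,s)\mathcal K(s)\mathcal P(s,0)\,ds. \tag{A1}$$

So, on $C^1$, $\mathcal P_\Sigma$ is an exponentially decaying semigroup plus a compact operator. The generator of such a semigroup has finitely many eigenvalues with non-negative real part, each of finite multiplicity, and the complementary part decays exponentially [17]. The corresponding generalized eigenfunctions are smooth, because $\mathcal K_\Sigma$ gains a derivative. A *growing mode* is an eigenfunction whose eigenvalue has positive real part.

*Proof of (i).* Expanding (14) to second order, every smooth linearized solution satisfies

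$$\frac d{dt}\mathcal H(u,u)=\frac{4b^2}{W(b)}|\delta\zeta|^2. \tag{A2}$$

We need two facts.

First, if $\delta\zeta\equiv0$, then $u_t\to0$. Indeed, $u_t$ is then a linearized solution with $\delta p=0$. The proof of Lemma 3 applies to it with $\rho=e^{-\gamma t}$.

Second, a time-independent solution $u_0$ lies in the kernel of $\mathcal H$. Indeed, the state $h_\Sigma+su_0$ has residual $O(s^2)$. By (16) and (18), $da-\nu\cdot dB=O(s^2)$ at that state. Restricting to $B=0$ gives $da=O(s^2)$.

Now consider the spectrum on the imaginary axis. A non-zero imaginary eigenvalue would give a non-constant periodic solution. By (A2) it would have $\delta\zeta\equiv0$, contradicting the first fact. A Jordan block at zero would give a solution $u_1+tu_0$ with $u_0\ne0$. By the second fact $\mathcal H$ is constant along it, which gives the same contradiction.

Hence, if there is no growing mode, every smooth linearized solution converges to an element of the kernel of $\mathcal H$. By (A2), $\mathcal H(u,u)\le0$ initially. Density gives $\mathcal I''\le0$. ∎

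*Proof of (ii).* Suppose that the solutions from an open set of data stay within $\epsilon_*$ of $\Sigma$ for $v\ge T$. On time intervals of length $\tau$, Duhamel's formula gives

$$\|\mathcal P-\mathcal P_\Sigma\|_{C^1\to C^0}+\|\mathcal T-\mathcal T_\Sigma\|_{C^2\to C^1}\le C_\tau\epsilon_* .$$

In (A1), the derivative lost here is recovered by $\mathcal K$ and $\mathcal K_\Sigma$. Therefore

$$\|\mathcal P(t+\tau,t)-\mathcal P_\Sigma(\tau)\|_{C^1\to C^1}\le Ce^{-2\gamma\tau}+C_\tau\epsilon_*. \tag{A3}$$

Let $\Pi$ be the spectral projection onto the eigenvalues with positive real part. For some $\omega>0$, $\mathcal P_\Sigma(\tau)$ expands the range of $\Pi$ by at least $ce^{2\omega\tau}$. On the kernel of $\Pi$ its norm is at most $Ce^{\omega\tau}$.

Choose $\tau$ large, and then $\epsilon_*$ small so that (A3) is at most 1. Each time step then preserves the cone $\|\Pi u\|>\|(1-\Pi)u\|$ and at least doubles $\|\Pi u\|$ within it. So two solutions whose difference lies in this cone at time $T$ cannot both stay near $\Sigma$.

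It remains to find such a pair in the given open set. Fix one solution, and fix the constant phases so that the two gauges agree at $v=T$. This only rotates $\Sigma$, and changes nearby solutions by small relative phases.

Take $u_*\ne0$ in the range of $\Pi$. Express the variation $h(T)+su_*$ in terms of $r$, and extend it smoothly to $[r_0,R]$. Solve the linearization of (5) backwards from $v=T$ to $v=0$, in mirror gauge. This is possible because it is a linear transport equation with a bounded non-local term. One extends the coefficients and that term beyond $[r_0,R]$, cuts off the velocity, and iterates along characteristics.

Call the result $\delta h(0)$. By forward uniqueness, the data $h(0)+s\,\delta h(0)$ produce the difference $su_*+o(s)$ at time $T$. For small $s$, these data lie in the open set and the difference lies in the cone. This is a contradiction. ∎

## Appendix B: The near-threshold regime

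Here we prove Theorem 3(a). By charge conjugation we take $q,Q>0$. Let $W_0=1-Q^2/r^2$ and

$$\|\psi\|_*^2=\int_{r_+}^R(r-r_+)|\psi_r|^2dr .$$

The Cauchy–Schwarz inequality gives

$$\int_r^R|\psi_r|\,dr\le\|\psi\|_*\,\ln^{1/2}\frac{R-r_+}{r-r_+}, \tag{B1}$$

so this norm embeds compactly in $L^2$. Hence (11) has a minimizer $f$. It is regular at the horizon, since the logarithmic solution has infinite norm. It is therefore unique up to a factor, and can be taken positive. At $q=q_c$, the form $\mathcal E$ has kernel spanned by $\psi_1=e^{i\vartheta}f$, and it is coercive on the $L^2$-orthogonal complement.

*The quartic term.* Let $N$ and $A$ be the RN functions. Evaluate $S=-\ln\sigma$ and $J=Q-\mathcal Q=\int_r^Rq^2r^2Af^2N^{-1}dr$ on $\psi_1$. Then $\mathcal I[r_+,z\psi_1]=RN_R-K|z|^4+O(|z|^6)$, where

$$K=\int\Big[\frac{J^2}{r^2}+\frac{\lambda r^2f^4}{8\pi}-\frac{W_0S^2}2+S\Big(\frac{2QJ}{r^2}-\mu^2r^2f^2\Big)\Big]dr .$$

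Put $P=r^2Nf_r$ and $Y=Pf-2AJ$. By (9),

$$Y_r=r^2N|\partial_r\psi_1|^2+\mu^2r^2f^2-2QJ/r^2 .$$

Using $W_0=(rN)_r$ and integrating by parts twice,

$$K=\int\Big[\frac{J^2}{r^2}+\frac{\lambda r^2f^4}{8\pi}-r|\partial_r\psi_1|^2Y\Big]dr .$$

We claim that $Y\le0$. Equation (9) gives $(P/f)_r\le\mu^2r^2$, so $P\le\mu^2r^2(r-r_+)f$. Also $0<A_r/A\le1/(r-r_+)$. Hence

$$A\,(Y/A)_r=r^2N|\partial_r\psi_1|^2+\mu^2r^2f^2-PfA_r/A\ge0 .$$

Since $Y(R)=0$, the claim follows. Thus $K>0$ for every subextremal charge.

*Coercivity.* Write $\psi=z\psi_1+\chi$ with $\chi\perp\psi_1$, and put $y=\|\chi\|_*$. The integrand of $\mathcal I$ is a smooth function of the quadratic quantities $\Theta=(S,J,|\psi|^2)$, now evaluated on $\psi$. They obey

$$\|\Theta\|_{L^1}\le C\|\psi\|_*^2,\qquad\|\Theta\|_\infty\le CX^2 .$$

For $\Theta'=\Theta[\psi]-|z|^2\Theta[\psi_1]$, these bounds and (B1) give $\|\Theta'\|_{L^1}\le C(|z|y+y^2)$ and $\|\Theta'\|_{L^2}\le CXy$. Taylor expansion in $\Theta$ then yields, for $q=q_c$ and small $X$,

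$$\mathcal I[r_+,\psi]-RN_R\le-cy^2-K|z|^4+C\big(|z|^6+|z|^3y+X^2y^2\big)\le-c\|\psi\|_*^4. \tag{B2}$$

*Continuity argument.* Assume $X\le X_*$, for a small fixed $X_*$. Then $\mathcal Q=Q+O(X_*^2)$ and $a\ge a(0)=r_++O(\delta_0^2)$. So $W\ge\frac12W_0(r_+)$ in the exterior. By (8),

$$\int_{r_+}^aW_0\,dr=\mathcal I[a,\psi]-\mathcal I[a,0],$$

and in particular $a-r_+=O(X_*^2)$.

Map $[a,R]$ affinely onto $[r_+,R]$. By the bounds on $\Theta$, replacing $(a,q)$ by $(r_+,q_c)$ changes the right side by at most $C(|a-r_+|+\delta_0)\|\psi\|_*^2$. With (B2),

$$\int_{r_+}^aW_0\,dr+c\|\psi\|_*^4\le C\big(|a-r_+|+\delta_0\big)\|\psi\|_*^2 .$$

If $a\ge r_+$, the integral absorbs the term containing $|a-r_+|$. If $a<r_+$, then $|a-r_+|\le C\delta_0^2$. In both cases $\|\psi\|_*^2\le C\delta_0$.

Since $V$ is bounded, (20) gives $X\le C\sqrt{\delta_0}<X_*$ for small $\delta_0$. The assumption therefore holds for all time, and so does (NE). ∎
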